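\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm,indentfirst}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hz}{\mathcal{H}_0}
\newcommand{\A}{\mathbf{A}}
\newcommand{\sm}{\sqrt{\mu}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{\Large Long-time dynamics of the wall-driven Boltzmann equation at arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a hard-sphere gas in a bounded planar domain whose diffusely reflecting wall slides and is unevenly heated. The Mach and Knudsen numbers are of order $\ve$, and the Reynolds number is arbitrary. For small $\ve$ we construct strong solutions for all times from large, rough, ill-prepared initial fluctuations. They are attracted by a compact invariant set, and finitely many hydrodynamic modes, independent of $\ve$, determine their asymptotic behavior. As $\ve\to0$, these attractors converge upper-semicontinuously to the Navier--Stokes--Fourier attractor, and their fractal dimension is asymptotically at most its Lyapunov dimension.
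\end{abstract}

\section{Introduction}

This paper concerns the behavior for large times of a gas that is stirred and heated by its container. Let $\Omega\subset\R^2$ be a bounded domain. In the diffusive scaling, the density $F(t,x,v)$, $v\in\R^3$, obeys the Boltzmann equation
\begin{equation}\label{BE}
\ve\partial_tF+v\cdot\nabla F=\ve^{-1}Q(F,F)\quad\mbox{in }\R^+\times\Omega\times\R^3 .
\end{equation}
Here $\ve$ is the Knudsen number, $\nabla=(\partial_1,\partial_2,0)$, and
$$
Q(F,G)=\int_{\R^3}\int_{\mathbb S^2}(F'G_*'-FG_*)\,|(v-v_*)\cdot\omega|\,d\omega\,dv_*
$$
is the hard-sphere collision operator. The wall has outer normal $n$, tangential velocity $\ve u_b(x)$ and temperature $T_b=1+\ve\theta_b(x)$. It reflects diffusely, that is, for $v\cdot n<0$,
\begin{equation}\label{BC}
F=\sqrt{2\pi}\,M_b\int_{v'\cdot n>0}F(v')\,v'\cdot n\,dv',\qquad
M_b=\frac{e^{-|v-\ve u_b|^2/2T_b}}{(2\pi)^{3/2}T_b^{2}} .
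\end{equation}
We put $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and write
\begin{equation}\label{IC}
F=\mu+\ve\sm f,\qquad f(0)=f_0 .
\end{equation}

As $\ve\to0$, the density, velocity and temperature fluctuations $(\rho,u,\theta)$ of $f$ are governed by the Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=k_1\Delta u, &&\dv u=0,\\
&\partial_t\big(\theta-\tfrac25\langle\theta\rangle\big)+u\cdot\nabla\theta=k_2\Delta\theta, &&\rho=\langle\theta\rangle-\theta,\\
&(u,\theta)=(u_b,\theta_b)\quad\mbox{on }\partial\Omega .
\end{aligned}
\end{equation}
The constants $k_1,k_2>0$ are the viscosity and the heat conductivity, and $\langle\cdot\rangle$ is the mean over $\Omega$. The nonlocal term appears because the wall conserves mass but not energy. A term of this kind was found in the low Mach number limit of compressible fluids in \cite{BFO}. System (\ref{NSF}) has a finite-dimensional global attractor for wall data of any size. It is natural to ask whether the gas itself has finitely many asymptotic degrees of freedom, and whether (\ref{NSF}) still describes it when $t\to\infty$ is taken before $\ve\to0$.

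There is a large literature on the limit $\ve\to0$. For renormalized solutions we refer to \cite{BGL,GSR}, and to \cite{JM} for bounded domains. These solutions are not known to define a dynamical system. Strong solutions without walls were treated in \cite{BU,GT,CGT}. The last two papers allow large data, but the gas is not driven.

For driven gases, the closest work is that of Esposito, Guo, Kim and Marra \cite{EGKM}. In three-dimensional domains, for small forces and small wall temperature variations, they construct a steady state and prove its exponential stability under small well-prepared perturbations, uniformly in $\ve$. See also \cite{WO,OW}. Solutions near a first bifurcation were studied in \cite{AN,AEMN}, and stable Couette flows at fixed Knudsen number in \cite{DLY,CZ}. In these works the long-time dynamics takes place near a steady state. To our knowledge, for general large wall data even the global existence of strong solutions was open, and no attractor theory was available.

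We answer the questions above for planar domains. Our results are the following.

\medskip

$(i)$ For arbitrary smooth wall data, every initial fluctuation with $\|f_0\|_{L^2}\le R$ yields a global strong solution, provided $\ve$ and a weighted sup norm of $F(0)-\mu$ are small in terms of $R$. No derivative of $f_0$ is needed. See Theorem \ref{T-global}.

\medskip

$(ii)$ These solutions are attracted by a compact invariant set $\A_\ve$. There are finitely many determining hydrodynamic modes, independent of $\ve$. See Theorem \ref{T-attr}.

\medskip

$(iii)$ For small $\ve$, and after a time independent of $\ve$, the solutions stay forever near the attractor $\A_0$ of (\ref{NSF}). In particular, $\A_\ve$ is upper-semicontinuous at $\ve=0$. See Theorem \ref{T-usc}.

\medskip

$(iv)$ The fractal dimension of $\A_\ve$ and the Lyapunov dimension of $\A_0$ satisfy
$$
\limsup_{\ve\to0}\dim_F\A_\ve\le\dim_L\A_0<\infty .
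$$
See Theorem \ref{T-dim}.

\medskip

We assume nothing about the stability of the fluid flow. On the other hand, the results concern the low Mach number regime only. We do not claim that $\A_\ve$ attracts densities far from $\mu$.

The main difficulty is to obtain estimates that are uniform in both $t$ and $\ve$ without a stable reference solution. We use the fact that the macroscopic equations of \cite{Guo04} contain the symmetric gradient of $(\rho,u_1,u_2)$ in the three variables $(t/\ve,x_1,x_2)$. A Korn inequality then shows that entropy production controls the macroscopic fields in $H^1+\ve L^2$. This allows us to use Hopf's extension and Ladyzhenskaya's inequality directly on (\ref{BE}). Korn inequalities in space were used in kinetic theory in \cite{DV,BCMT}, and space-time inequalities with negative norms in \cite{AAMN}. The attractor is then obtained by the quasi-stability method of Chueshov and Lasiecka \cite{CL}.

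\section{Preliminaries and local well-posedness}

Let $w=e^{|v|^2/8}$, and let $\nu$ be the collision frequency, so that $\nu_0(1+|v|)\le\nu\le C(1+|v|)$. For functions of $v$ we write $|g|_2$ for the $L^2$ norm, and
$$
|g|_\nu=|\nu^{1/2}g|_2,\qquad |g|_*=|w^{-1}g|_2 .
$$
The $L^2(\Omega)$ norms of these three quantities are $\|g\|$, $\|g\|_\nu$ and $\|g\|_*$. We also write $\|\cdot\|$ and $\|\cdot\|_p$ for the $L^2$ and $L^p$ norms of functions of $x$. The phase space is $L^2=L^2(\Omega\times\R^3)$, with inner product $(\cdot,\cdot)$. We put $\bar v=(v_1,v_2)$.

Let $e=(1,v,\frac12(|v|^2-3))\sm$, and let $P$ be the orthogonal projection in $L^2(\R^3)$ onto the span of its components. We write
$$
Pg=X\cdot e,\qquad X=(\rho,u,\theta),\qquad g^\perp=g-Pg .
$$
With $\T=\ve\partial_t+v\cdot\nabla$, equation (\ref{BE}) becomes
\begin{equation}\label{eqf}
\T f+\ve^{-1}Lf=\Gamma(f,f),
\end{equation}
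where $L=\nu-K$ is the linearized operator and $\Gamma$ is bilinear and symmetric.

We recall some classical facts \cite{CIP,Guo10}. The operator $L$ is self-adjoint, $PL=0$, $P\Gamma=0$, and
\begin{gather}
\int gLg\,dv\ge c|g^\perp|_\nu^2,\qquad |\nu^{-1/2}Lg|_2\le C|g^\perp|_\nu,\label{Lest}\\
|\nu^{-1/2}\Gamma(f,g)|_2\le C|f|_\nu|g|_\nu,\qquad |w\Gamma(f,g)|\le C\nu\sup|wf|\sup|wg| .\label{Gest}
\end{gather}
The last bound also holds separately for the gain part $\Gamma^+$ and the loss part. The kernel of $K$ satisfies
$$
|k(v,v')|\le C\big(|v-v'|+|v-v'|^{-1}\big)e^{-|v-v'|^2/8},\qquad
\int|k(v,v')|\frac{w(v)}{w(v')}\,dv'\le\frac C{1+|v|},
$$
see \cite[Lemma 3]{Guo10}. Cutting off large velocities and the diagonal, we find for each $\eta>0$ arbitrarily large $N$ such that
\begin{equation}\label{Kest}
|wKg(v)|\le\eta\sup|wg|+N\mathbf 1_{|v|\le N}\int_{|v'|\le N}|g|\,dv' .
\end{equation}

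\subsection{Assumptions}

Throughout, $\Omega$ is bounded, connected and smooth. It need not be convex or simply connected. The functions $u_b:\partial\Omega\to\R^3$ and $\theta_b:\partial\Omega\to\R$ are smooth, and $u_b\cdot n=0$. Constants may depend on $\Omega,u_b,\theta_b$, but never on $\ve$.

Write $M_b=\mu+\ve\sm\,r_\ve$ and $r_0=\big(u_b\cdot v+\frac12\theta_b(|v|^2-4)\big)\sm$. For small $\ve$,
$$
|wr_\ve|\le C,\qquad |w(r_\ve-r_0)|\le C\ve,\qquad \int_{v\cdot n<0}r_\ve\sm\,v\cdot n\,dv=0,
$$
and the last identity also holds for $r_0$. Condition (\ref{BC}) is the case $g=f$, $\kappa=1$ of
\begin{equation}\label{bcf}
g=z[g](\sm+\ve r_\ve)+\kappa r_\ve\ \ \mbox{for }v\cdot n<0,\qquad z[g]=\sqrt{2\pi}\int_{v\cdot n>0}g\sm\,v\cdot n\,dv .
\end{equation}
It makes the mass flux through the wall vanish, so mass is conserved.

By a \emph{solution} on $[0,T]$ we mean a function $f\in C([0,T];L^2)$ that satisfies (\ref{eqf}) along almost every characteristic, satisfies (\ref{BC}), and obeys
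\begin{equation}\label{class}
F\ge0,\qquad (f,\sm)=0,\qquad a(t):=\ve\|wf(t)\|_\infty+\ve\le\delta .
\end{equation}
The constant $\delta>0$ depends only on $\Omega,u_b,\theta_b$, and will be decreased finitely many times. Solutions have bounded traces. Green's formula holds for them, and for their nonlinear functions, by integration along characteristics.

\subsection{The fluid system}

We identify $Y=(\rho,u,\theta)$ with $Y\cdot e\in L^2$. For $\kappa\in\R$ let
$$
\V_\kappa=\big\{Y\in H^1(\Omega)^5:\ \dv u=0,\ \rho=\langle\theta\rangle-\theta,\ (u,\theta)|_{\partial\Omega}=\kappa(u_b,\theta_b)\big\}.
$$
Let $\mathcal C\subset\V_0$ consist of the elements with $u,\theta\in C_c^\infty(\Omega)$. Let $\Hz$ be its closure in $L^2$, which contains every $\V_\kappa$, and let $\Pi$ be the orthogonal projection onto $\Hz$. We note that
\begin{equation}\label{orth}
P(v\cdot\nabla\xi)=0\quad\mbox{if}\quad \xi=\big(\varphi\cdot v+\tfrac12\zeta(|v|^2-5)+{\rm const}\big)\sm,\quad\dv\varphi=0 .
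\end{equation}
Every element of $\mathcal C$ has this form.

System (\ref{NSF}) generates a semigroup $S_0(t)$ on $\Hz$, with a global attractor $\A_0$. We denote by $S_0'(t,Y)$ the solution operator of its linearization along $S_0(t)Y$. See the Appendix.

\subsection{Local well-posedness}

\begin{theorem}\label{T-local}
There are $C_1>1$ and $\tau_1>0$ with the following property. If $f_0$ satisfies $(\ref{class})$ and $C_1a(0)\le\delta$, then there is a solution on $[0,\tau_1\ve^2]$, and $a(t)\le C_1a(0)$. Solutions are uniquely determined by their initial data.
\end{theorem}

\begin{proof}
Let $h(\tau,y,v)=\ve f(\ve^2\tau,\ve y,v)$, $y\in\Omega/\ve$. Then $\partial_\tau h+v\cdot\nabla h+Lh=\Gamma(h,h)$, with incoming values $z[h]M_b/\sm+\ve r_\ve$.

Let $t_*(y,v)$ be the backward exit time. Any two points of $\partial(\Omega/\ve)$ satisfy $|(y-y')\cdot n(y)|\le C\ve|y-y'|^2$. Hence $t_*\ge c\,v\cdot n/(\ve|v|^2)$ at outgoing boundary points, and so
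\begin{equation}\label{chord}
\int_{v\cdot n>0}e^{-\nu_0t_*/2}\sm\,v\cdot n\,dv\le C\ve .
\end{equation}

Consider first the linear equation $\partial_\tau h+v\cdot\nabla h+\sigma h=G$, where $\sigma\ge\nu/2$, with the same boundary condition. Integration along characteristics reduces it to a linear equation for $z[h]$. By (\ref{chord}), the positive operator in that equation has norm $O(\ve)$ on $L^\infty$. A Neumann series gives a unique bounded solution, and
$$
\sup|wh|\le C\big(\sup|wh(0)|+\ve+\sup|wG/\nu|\big).
$$
On $[0,\tau_1]$, any part $G'$ of $G$ may instead be estimated by $C\tau_1\sup|wG'|$.

Now start from $h^0=0$ and put $F^j=\mu+\sm h^j$. Define $h^{j+1}$ by taking for $\sigma$ the collision frequency of $F^j$, and $G=Kh^j+\Gamma^+(h^j,h^j)$. Then $F^{j+1}$ solves a damped transport equation with source $Q^+(F^j,F^j)$ and condition (\ref{BC}), so it is nonnegative. The numbers $A_j=\sup|wh^j|$ satisfy
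$$
A_{j+1}\le C\big(a(0)+\tau_1A_j+A_j^2\big).
$$
For small $\tau_1$ and $\delta$ they stay below $Ca(0)$, which also ensures $\sigma\ge\nu/2$. Differences of successive iterates contract by the factor $C(\tau_1+\delta)$. The same estimate gives uniqueness.
\end{proof}

To continue solutions we must control the concentration at the scale of the mean free path,
$$
b(t)=\sup_{x_0\in\R^2}\|f(t)\|_{L^2((\Omega\cap B(x_0,\ve))\times\R^3)} .
$$
The next lemma is a localized form of the $L^2$--$L^\infty$ argument of \cite{Guo10,EGKM}.

\begin{lemma}\label{L-sup}
There is $\tau_2>0$ such that every solution satisfies, for $t\ge\tau_2\ve^2$,
$$
a(t)\le\frac1{4C_1}\sup_{[t-\tau_2\ve^2,t]}a+C\Big(\ve+\sup_{[t-\tau_2\ve^2,t]}b\Big).
$$
\end{lemma}

\begin{proof}
Let $A$ and $B$ be the two suprema, and let $h$ be as above. Since the space dimension is two, the $L^2$ norm of $h$ over any unit disc is at most $B$. Given $\eta$, take $N$ as in (\ref{Kest}) with $e^{-\nu_0N}\le\eta$. Duhamel's formula over the time $\min\{N,t_*\}$ gives
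\begin{equation}\label{duh}
\begin{aligned}
|wh(\tau,y,v)|\le{}&C(\eta A+A^2+\ve)+C\mathbf 1_{t_*<N}\,e^{-\nu_0t_*}|z[h](\tau-t_*,y-t_*\bar v)|\\
&+N\mathbf 1_{|v|\le N}\int_0^{\min\{N,t_*\}}\!\!\int_{|v'|\le N}|h(\tau-s,y-s\bar v,v')|\,dv'ds .
\end{aligned}
\end{equation}

Integrate the last term in $v$. The part $s<s_0$ contributes at most $C_Ns_0A$. For $s>s_0$, the change of variables $\bar v\mapsto y-s\bar v$ gives at most $C_Ns_0^{-2}B$. With a suitable $s_0$, the total is at most $\eta A+C_\eta B$.

Put $Z_\eta=\eta A+A^2+\ve+C_\eta B$. Integrating (\ref{duh}) over outgoing velocities at the wall and using (\ref{chord}), we get $|z[h]|\le CZ_\eta$ after a delay $N$. Integrating (\ref{duh}) at interior points, we then get $\int|h|\,dv\le CZ_\eta$ after a delay $2N$. Insert these two bounds in (\ref{duh}), written for another pair $(\eta',N')$. After a delay $\tau_2=2N+N'$ we obtain
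$$
|wh|\le C(\eta'A+A^2+\ve)+C(1+N')^2Z_\eta .
$$
It remains to choose $\eta'$, then $\eta$, and then $\delta\ge A$ small.
\end{proof}

\section{Macroscopic estimates}

In this section $I=(t_0,t_1)$, $g\in C(\bar I;L^2)$, $\T g\in L^2(I;L^2)$, and
\begin{equation}\label{dec}
g=X\cdot e+\N(X)+\cR,\qquad Pg=X\cdot e .
\end{equation}
Here $\N$ maps $\R^5$ to functions of $v$, vanishes at $0$, and is Lipschitz for the norm $|\cdot|_*$. The choice $\N=0$, $\cR=g^\perp$ is always allowed. We set
\begin{gather*}
\mathcal D_I^2=\int_I\big(\|\T g\|_*^2+\ve^{-2}\|\cR\|_*^2\big)dt,\\
[X]_I^2=\inf_{X=X^1+X^2}\int_I\big(\|X^1\|_{H^1}^2+\|\ve\partial_tX^1\|^2+\ve^{-2}\|X^2\|^2\big)dt .
\end{gather*}
Let $J=e^{\ve^2\Delta}$, with Neumann boundary condition. It is a contraction on $L^2(\Omega)$ and on $L^\infty(\Omega)$. Treating $X^1$ and $X^2$ separately, we see that
\begin{gather}
\int_I\big(\|JX\|_{H^1}^2+\ve^{-2}\|X-JX\|^2\big)dt\le C[X]_I^2,\label{Jest}\\
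\int_{t_0+h}^{t_1}\|X(t)-X(t-h)\|^2dt\le C\big(h^2\ve^{-2}+\ve^2\big)[X]_I^2 .\label{shift}
\end{gather}

\begin{lemma}\label{L-korn}
If $\Lip\N$ is sufficiently small, then
$$
[X]_I^2\le C\Big(\mathcal D_I^2+\int_I\|X\|^2dt+\|g(t_0)\|_*^2\Big),
$$
with $C$ independent of $I$. The last term can be omitted if $|I|\ge\ve$.
\end{lemma}

\begin{proof}
Suppose first that $|I|\ge\ve$. Put $s=t/\ve$, $\partial_0=\partial_s$ and $v_0=1$. Write
$$
X\cdot e=(p_0+p_1v_1+p_2v_2+p_3v_3+p_4|v|^2)\sm ,
$$
so that $p$ is an invertible linear function of $X$. Then
$$
\T(X\cdot e)=\Big(\sum_{i,j=0}^2\partial_ip_j\,v_iv_j+\sum_{i=0}^2\big(\partial_ip_3\,v_iv_3+\partial_ip_4\,v_i|v|^2\big)\Big)\sm .
$$
The twelve polynomials $v_iv_j$ $(i\le j)$, $v_iv_3$, $v_i|v|^2$ are linearly independent. Hence each component of
\begin{equation}\label{Aop}
\mathbb Ap=\big(\partial_ip_j+\partial_jp_i,\ \partial_ip_3,\ \partial_ip_4\big)_{0\le i,j\le2}
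\end{equation}
is the integral of $\T(X\cdot e)$ against a bounded function supported in $|v|\le1$.

For any splitting $X=X^1+X^2$,
$$
\T(X\cdot e)=\big(\T g-\T\N(X^1)\big)-\T\big(\cR+\N(X)-\N(X^1)\big).
$$
Therefore $\mathbb Ap=G_0+\dv_{s,x}G_1$, where
$$
|G_0|\le C\big(|\T g|_*+\Lip\N\,|\nabla_{s,x}X^1|\big),\qquad |G_1|\le C\big(|\cR|_*+\Lip\N\,|X^2|\big).
$$
Theorem \ref{A-korn} gives
$$
[X]_I^2\le C\Big(\mathcal D_I^2+\int_I\|X\|^2dt+(\Lip\N)^2[X]_I^2\Big).
$$
Since $[X]_I$ is finite, the last term can be absorbed.

If $|I|<\ve$, extend $g(t_0)$ by zero outside $\Omega$, and define
$$
g(t,x,v)=e^{(t-t_0)/\ve^2}g\big(t_0,x+(t_0-t)\bar v/\ve,v\big),\qquad t_0-\ve<t<t_0 .
$$
On this interval $\T g=\ve^{-1}g$, and (\ref{dec}) defines $X$ and $\cR$ with $|X|+|\cR|_*\le C|g|_*$. Moreover, $\int\ve^{-2}\|g\|_*^2dt\le\|g(t_0)\|_*^2$. We apply the first case on $(t_0-\ve,t_1)$.
\end{proof}

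We also need a trace inequality. Extend $n$ smoothly to $\bar\Omega$, and let $\psi=\mathbf 1_{|v|\le1}\max\{-v\cdot n,0\}$. Green's formula for $g^2\psi$ gives
\begin{equation}\label{trace}
\int_I\int_{\partial\Omega}\int g^2\psi^2\le C\ve\|g(t_1)\|_*^2+C\int_I\|g\|_*\big(\|g\|_*+\|\T g\|_*\big)dt .
\end{equation}

We call $g$ \emph{admissible} if $wg$ is bounded, $P\T g=0$, $(g,\sm)=0$, and (\ref{bcf}) holds for some constant $\kappa$. Solutions are admissible with $\kappa=1$, and their differences with $\kappa=0$. Put
$$
\E_I^2=\mathcal D_I^2+\kappa^2|I|,\qquad T_0=2\operatorname{diam}\Omega+1 .
$$
The following lemma combines a Poincar\'e inequality, the fluid boundary condition and the damping of sound by the wall. The last effect is known from \cite{DGLM,JM}, where it is proved with boundary layers.

\begin{lemma}\label{L-wall}
For each $\eta\in(0,1)$ there is $\ve_\eta>0$ with the following property. If $g$ is admissible, $|I|\ge T_0\ve$ and $\ve+\Lip\N\le\ve_\eta$, then there is $Y:I\to\V_\kappa$ such that
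$$
\int_I\|Y\|_{H^1}^2dt\le C\E_I^2,\qquad \int_I\|X-Y\|^2dt\le\eta^2\E_I^2 .
$$
The constant $C$ is independent of $\eta$ and $I$.
\end{lemma}

\begin{proof}
We can cover $I$ by subintervals of length $T_0\ve$ with overlap at most two, so we may assume $|I|=T_0\ve$. We use the variable $s=(t-t_0)/\ve$. All integrals, including the one in $\E$, are now taken over $\mathcal O=(0,T_0)\times\Omega$.

\medskip
\noindent$(i)$ Limits: Consider admissible $g_j$ with $\ve_j+\Lip\N_j\to0$ and $\E_j+\|X_j\|_{L^2(\mathcal O)}\le\Lambda$. By Lemma \ref{L-korn}, along a subsequence, $\kappa_j\to\kappa$ and $X_j\to X$ in $L^2(\mathcal O)$, with $\|X\|_{H^1(\mathcal O)}\le C\Lambda$. Also, $\int\|g_j-X\cdot e\|_*^2ds\to0$.

Apply (\ref{trace}) to $g_j-X\cdot e$ multiplied by a cutoff in $s$. It shows that the incoming traces converge in $L^2(\psi^2)$, locally in $s$. By (\ref{bcf}), at almost every point of the wall $X\cdot e-\kappa r_0$ is a multiple of $\sm$. Thus $(u,\theta)=\kappa(u_b,\theta_b)$ there.

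\medskip
\noindent$(ii)$ The limit is stationary: From $P\T g_j=0$ we get
$$
\partial_s\rho+\dv u=0,\qquad \partial_su+\nabla(\rho+\theta)=0,\qquad \partial_s\theta+\tfrac23\dv u=0 .
$$
After mollifying in $s$, we may assume that $X$ is smooth in $s$. Then $q=\partial_s(\rho+\theta)=\frac52\partial_s\theta$ solves $\partial_s^2q=\frac53\Delta q$. Both $q$ and $\nabla q=-\partial_s^2u$ vanish on the wall, so $q=0$ by Theorem \ref{A-wave}.

It follows that $\dv u=0$ and $\partial_s\rho=\partial_s\theta=0$. The field $\partial_su$ is a gradient, is divergence free, and vanishes on the wall. Hence it is zero, and so is $\nabla(\rho+\theta)$. Since $\langle\rho\rangle=0$, we conclude that $X$ is an element of $\V_\kappa$ independent of $s$.

\medskip
\noindent$(iii)$ A Poincar\'e inequality: We claim that $\|X\|_{L^2(\mathcal O)}\le C\E$ when $\ve+\Lip\N$ is small. The hypotheses are preserved when $g$ is multiplied by a constant and $\kappa,\N$ are rescaled accordingly. So if the claim fails, there is a sequence as in $(i)$ with $\|X_j\|_{L^2(\mathcal O)}=1$ and $\E_j\to0$.

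Its limit belongs to $\V_0$ and satisfies $v\cdot\nabla(X\cdot e)=0$. By (\ref{Aop}), $\theta$ and $u_3$ are constant and $(u_1,u_2)$ is a rigid motion. The boundary condition forces $X=0$, a contradiction.

\medskip
\noindent$(iv)$ Conclusion: By $(iii)$, all limits of sequences with $\E_j=1$ are bounded in $H^1(\mathcal O)$ by a fixed constant $C'$. Suppose that the lemma fails for some $\eta$, with $C=(C'+1)^2$. Take a sequence of counterexamples with $\E_j=1$ and limit $X$, and fix $Y_b\in\V_1$. Then $Y_j=X+(\kappa_j-\kappa)Y_b$ has both required properties for large $j$, a contradiction.
\end{proof}

\begin{lemma}\label{L-modes}
For each $\eta>0$ there is an orthogonal projection $\Pi_\eta$ onto a finite-dimensional subspace of $\mathcal C$ with the following property. If $\ve$ is small enough in terms of $\eta$, $g$ is admissible, $\N=0$ and $|I|\ge T_0\ve$, then
$$
\|g-\Pi_\eta g\|_{L^2(I;L^2)}\le\eta\,\E_I,\qquad \|\Pi_\eta g\|_{H^1(I;L^2)}\le C_\eta\E_I .
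$$
\end{lemma}

\begin{proof}
Bounded subsets of $\Hz\cap H^1$ are precompact in $\Hz$, and $\mathcal C$ is dense in $\Hz$. So we can choose $\Pi_\eta$ with $\|Y-\Pi_\eta Y\|\le\eta\|Y\|_{H^1}$ on $\Hz\cap H^1$. Lemma \ref{L-wall} gives
$$
\|g\|_{L^2(I;L^2)}\le C\E_I,\qquad \|(1-\Pi_\eta)Pg\|_{L^2(I;L^2)}\le C\eta\,\E_I .
$$
Whenever $\N=0$, we agree from now on, including in the statement of this lemma, to use the stronger norm $\|g^\perp\|_\nu$ in place of $\|\cR\|_*$ in $\mathcal D_I$ and $\E_I$. The previous lemmas remain valid with this convention, and $\|g^\perp\|_{L^2(I;L^2)}\le C\ve\E_I$. The first estimate follows after renaming $\eta$.

For $\xi\in\mathcal C$, the conditions $P\T g=0$ and $(g,\sm)=0$, together with (\ref{orth}), give
\begin{equation}\label{slow}
\frac d{dt}(g,\xi)=\ve^{-1}(g^\perp,v\cdot\nabla\xi).
\end{equation}
This proves the second estimate.
\end{proof}

\section{Global well-posedness}

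\begin{theorem}\label{T-global}
For each $R>0$ there is $\delta_R>0$ with the following property. Let
$$
\U_{\ve,R}=\big\{f_0:\ \mu+\ve\sm f_0\ge0,\ (f_0,\sm)=0,\ \|f_0\|\le R,\ \ve\|wf_0\|_\infty+\ve\le\delta_R\big\}.
$$
For every $f_0\in\U_{\ve,R}$, problem $(\ref{BE})$--$(\ref{IC})$ has a unique solution $f(t)=S_\ve(t)f_0$ on $[0,\infty)$. It satisfies
\begin{equation}\label{diss}
\|f(t)\|\le C_2\big(1+e^{-ct}\|f_0\|^2\big)\ \ (t\ge0),\qquad a(t)\le C_R\,\ve^{1/6}\ \ (t\ge1),
\end{equation}
where $C_2$ and $c>0$ are independent of $R$ and $\ve$.
\end{theorem}

\begin{remark}\rm
Let $\rho_0,u_0,\theta_0$ be any bounded measurable functions with $\langle\rho_0\rangle=0$. The theorem applies, for small $\ve$, to the local Maxwellian with density $1+\ve\rho_0$, velocity $\ve u_0$ and temperature $1+\ve\theta_0$. It also allows $f_0^\perp$ to be of order one. \qed
\end{remark}

In the lemmas below, $f$ is a solution on some interval $[0,T]$, and the constants do not depend on $T$. We put $m=|f|_\nu$ and $\Phi(F)=F\log(F/\mu)-F+\mu$. The scaled entropy and entropy production are
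$$
H=\ve^{-2}\iint\Phi(F)\,dv\,dx,\qquad D=\int_\Omega\mathsf d\,dx,
$$
where
$$
\mathsf d=\ve^{-4}\iiint\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2|(v-v_*)\cdot\omega|\,d\omega\,dv_*dv .
$$
By (\ref{class}) we have $|F-\mu|\le C\delta\mu^{3/4}$. Since $(\sqrt F-\sm)^2\le\Phi(F)\le(F-\mu)^2/\mu$, it follows that
\begin{equation}\label{Hequiv}
c\|f\|_*^2\le H\le\|f\|^2 .
\end{equation}

\subsection{Entropy estimates}

We first compare $F$ with its local Maxwellian, working with square roots as in \cite{GSR}.

\begin{lemma}\label{L-loc}
The function $f$ has a decomposition $(\ref{dec})$ with $\Lip\N\le C\delta$ such that, almost everywhere in $(t,x)$,
$$
|\N(X)|_\nu\le C\ve|(u,\theta)|^2,\qquad |\T f|_*^2+\ve^{-2}|\cR|_*^2+|\cR|_\nu^4\le C\mathsf d .
$$
In particular, $m^4\le C(|X|^4+\mathsf d)$.
\end{lemma}

\begin{proof}
Let $M=M[\ve X]$ be the Maxwellian with the same mass, momentum and energy as $F$. Note that $\ve|X|\le C\delta$, and that $Y\mapsto\mu^{-3/4}M[Y]\in L^\infty$ is smooth near $0$. Define
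$$
\N(X)=\frac{M[\ve X]-\mu}{\ve\sm}-X\cdot e,\qquad \cR=\frac{F-M}{\ve\sm} .
$$
Then $\N$ is $C\delta$-Lipschitz on the ball $\ve|X|\le C\delta$, and we extend it by radial retraction. The first estimate follows from Taylor's formula and the identity
$$
M[\ve X]=(1+\ve\rho)\,M\big[\ve(0,u,\theta)/(1+\ve\rho)\big].
$$

Write $\sqrt F=\sqrt M(1+k)$, and let $|\cdot|_M$ be the norm of $L^2(M\,dv)$. We have $k^2M\le|F-M|\le C\delta\mu^{3/4}$, so $|(1+|v|^2)k|_M\le C\sqrt\delta$. The function $2k+k^2$ is orthogonal in $L^2(M\,dv)$ to $1,v,|v|^2$. Hence the projection of $k$ onto their span has norm at most $C\sqrt\delta\,|k|_M$. Next,
$$
\sqrt{F'F_*'}-\sqrt{FF_*}=\sqrt{MM_*}\,\big((k'+k_*'-k-k_*)+(k'k_*'-kk_*)\big).
$$
In the norm that defines $\mathsf d$, the quadratic part is at most $C|k|_M|\nu^{1/2}k|_M\le C\sqrt\delta\,|k|_M$. The coercivity in (\ref{Lest}) holds uniformly for $M$ near $\mu$, by translation and dilation. It bounds the linear part from below by $(c-C\sqrt\delta)|k|_M$. For small $\delta$ we obtain $|k|_M\le C\ve^2\sqrt{\mathsf d}$.

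Since $|F-M|\le C|k|\sqrt M\mu^{3/8}$, this gives $|\cR|_*\le|w^{-1/2}\cR|_2\le C\ve\sqrt{\mathsf d}$. Using also $|w\cR|\le C\delta/\ve$, we get
$$
|\cR|_\nu^2\le|w^{-1/2}\cR|_2\,|\nu w^{1/2}\cR|_2\le C\sqrt{\mathsf d}.
$$
Finally, $\T f=\ve^{-2}\mu^{-1/2}Q(F,F)$. We factor $F'F_*'-FF_*$ as a difference of squares and use $\sqrt{F'F_*'}+\sqrt{FF_*}\le C(\mu\mu_*)^{3/8}$. The Cauchy--Schwarz inequality gives $|\T f|_*^2\le C\mathsf d$.
\end{proof}

\begin{lemma}\label{L-ent}
Let $I=(t_0,t_1)$ with $|I|\le2$, and put $E=1+e^{-ct_0}\|f_0\|^2$, with $c>0$ small. Then
$$
\sup_IH+\int_ID\,dt+[X]_I^2\le CE,\qquad \int_I\|m\|_4^4\,dt\le CE^2 .
$$
\end{lemma}

\begin{proof}
\noindent$(i)$ Hopf's extension: Let $\varrho=\operatorname{dist}(x,\partial\Omega)$ and $\Omega_\sigma=\{\varrho<\sigma\}$, with $\sigma$ small. There are smooth $\varphi,\zeta$, vanishing outside $\Omega_\sigma$, such that
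$$
\dv\varphi=0,\qquad(\varphi,\zeta)|_{\partial\Omega}=(u_b,\theta_b)/T_b,\qquad |(\varphi,\zeta)|+\sigma|\nabla(\varphi,\zeta)|\le C .
$$
Indeed, take $(\varphi_1,\varphi_2)=\nabla^\perp(\chi(\varrho/\sigma)\varrho\gamma)$, where $\chi$ is a cutoff and $\gamma$ extends the appropriately signed tangential component of $u_b/T_b$. For $\varphi_3$ and $\zeta$, multiply any extensions by $\chi(\varrho/\sigma)$. Put
$$
\Psi=\varphi\cdot v+\tfrac12\zeta(|v|^2-5),\qquad \ell=\Psi\sm .
$$
On the wall, $\log(M_b/\mu)-\ve\Psi$ is independent of $v$.

\medskip
\noindent$(ii)$ Entropy balance: Apply Green's formula to $\Phi(F)-\ve\Psi F$. Since the mass flux vanishes, the flux of this quantity through the wall is
$$
\int F\log(F/M_b)\,v\cdot n\,dv\ge0 .
$$
This is the Darroz\`es--Guiraud inequality. It follows from (\ref{BC}) and Jensen's inequality, because $\sqrt{2\pi}M_b|v\cdot n|\,dv$ is a probability measure on each half-space. Using $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$ and (\ref{orth}), we find on any interval $I$ that
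\begin{equation}\label{bal}
\big[H-(f,\ell)\big]_{t_0}^{t_1}+\int_ID\,dt\le-\ve^{-1}\int_I(f^\perp,v\cdot\nabla\ell)\,dt .
\end{equation}
To justify this where $F$ vanishes, replace $\Phi(F)$ by $\Phi(F+\lambda\mu)$. Replacing $F$ by $F+\lambda\mu$ in the collision term then costs $O(\lambda|\log\lambda|)$, and we let $\lambda\to0$.

\medskip
\noindent$(iii)$ Absorbing the work of the wall: By Lemma \ref{L-loc}, the right-hand side of (\ref{bal}) is at most
\begin{equation}\label{work}
\int_I\Big(\frac C\sigma\int_{\Omega_\sigma}|(u,\theta)|^2dx+\frac14D+\frac C\sigma\Big)dt,
\end{equation}
with $C$ independent of $\sigma$. Integration along normals shows that the velocity and temperature of any $Y\in\V_1$ satisfy
$$
\sigma^{-1}\int_{\Omega_\sigma}|(u_Y,\theta_Y)|^2dx\le C+C\sigma\|Y\|_{H^1}^2 .
$$

Let $|I|\ge T_0\ve$. By Lemma \ref{L-loc}, $\E_I^2\le C\int_I(D+1)dt$. Lemma \ref{L-wall} with $\eta=\sigma$ then bounds the first term of (\ref{work}) by $C|I|+C\sigma\int_I(D+1)dt$. We fix $\sigma$ with $C\sigma\le1/4$, and decrease $\delta$ so that this use of Lemma \ref{L-wall} is allowed.

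The same lemma gives $\int_I\|X\|^2dt\le C\int_I(D+1)dt$. Moreover, $H\le\|f\|^2\le C(\|X\|^2+1+D)$ and $|(f,\ell)|\le C\sqrt H$. Therefore
\begin{equation}\label{ent2}
H(t_1)+\int_I(D+H)\,dt\le C\big(H(t_0)+1+|I|\big).
\end{equation}
For $|I|<T_0\ve$, the same inequality follows from (\ref{bal}), (\ref{work}), the bound $\|X\|^2\le CH$ and Gronwall's lemma.

\medskip
\noindent$(iv)$ Conclusion: Integrate (\ref{ent2}) over $t_0\in(t,t+T_1)$, with $t_1=t+T_1$, and then use (\ref{ent2}) once more. This gives
$$
T_1H(t+T_1)\le CH(t)+C(1+T_1)^2 .
$$
Fixing $T_1$ large and iterating, we get $H(t)\le C(1+e^{-ct}H(0))$. The first assertion now follows from (\ref{Hequiv}), (\ref{ent2}) and Lemma \ref{L-korn}.

By Ladyzhenskaya's inequality and the bound $\|X\|_\infty\le C\delta/\ve$,
$$
\|X\|_4^4\le C\|X\|^2\|JX\|_{H^1}^2+C\delta^2\ve^{-2}\|X-JX\|^2 .
$$
The second assertion follows from (\ref{Jest}) and Lemma \ref{L-loc}.
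\end{proof}

\subsection{Energy estimates}

\begin{lemma}\label{L-energy}
Let $wg$ be bounded, and let $\T g+\ve^{-1}Lg=G$ with $PG=0$. Suppose that $g=z[g]\sm+q$ for $v\cdot n<0$, where
$$
|wq|\le C\ve\big(|z[g]|+\kappa\big),\qquad \int_{v\cdot n<0}q\sm\,v\cdot n\,dv=0,
$$
and $\kappa\in\{0,1\}$. Then, for small $\ve$,
$$
\|g(t_1)\|^2+\int_I\ve^{-2}\|g^\perp\|_\nu^2dt\le C\|g(t_0)\|^2+C\int_I\big(\|\nu^{-1/2}G\|^2+\|g\|^2+\kappa\big)dt .
$$
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $(2\pi)^{-1/2}z[g]^2\le\int_{v\cdot n>0}g^2\,v\cdot n\,dv$. Hence $\int g^2\,v\cdot n\,dv\ge-C\ve^2(z[g]^2+\kappa)$ on the wall. Green's formula and (\ref{Lest}) give
$$
\frac d{dt}\|g\|^2+c\ve^{-2}\|g^\perp\|_\nu^2\le C\|\nu^{-1/2}G\|^2+C\ve\int_{\partial\Omega}\big(z[g]^2+\kappa\big).
$$
The boundary condition implies $z[g]^2\le C\int g^2\psi^2dv+C\kappa$. We insert (\ref{trace}) and the bound
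\begin{equation}\label{Tg}
\|\T g\|_*\le C\big(\ve^{-1}\|g^\perp\|_\nu+\|\nu^{-1/2}G\|\big).
\end{equation}
The terms containing $\|g(t_1)\|^2$ and $\ve^{-2}\|g^\perp\|_\nu^2$ carry a factor $\ve$ and are absorbed.
\end{proof}

\begin{lemma}\label{L-apriori}
With $I$ and $E$ as in Lemma \ref{L-ent}, and $|I|\le1$,
$$
\sup_I\|f\|^2+\int_I\big(\ve^{-2}\|f^\perp\|_\nu^2+\|\T f\|_*^2\big)dt\le CE^2 .
$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{L-energy} to $g=f-\ell$, with $G=\Gamma(f,f)-v\cdot\nabla\ell$. By (\ref{orth}), $PG=0$. On the wall we have $z[\ell]=-\zeta/2$, so that
$$
q=\ve z[f]\,r_\ve+r_\ve-r_0/T_b .
$$
This satisfies the hypotheses with $\kappa=1$. Moreover, $\|\nu^{-1/2}G\|^2+\|g\|^2\le C(1+\|m\|_4^4)$, which Lemma \ref{L-ent} controls.

If $t_0\le1$, we start the estimate at time $0$. Otherwise we start it at a time in $(t_0-1,t_0)$ at which $\|f\|^4\le C\|m\|_4^4\le CE^2$.
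\end{proof}

\begin{lemma}\label{L-stab}
Let $g=f^1-f^2$ be the difference of two solutions on $\bar I$ with $\|f^i(t_0)\|\le R$. If $|I|\le T$, then, with $\N=0$,
\begin{equation}\label{stab}
\sup_I\|g\|+\E_I\le C_{R,T}\|g(t_0)\| .
\end{equation}
Moreover, for $0<\tau\le1$ and $t_0+\tau\le t\le t_1$,
\begin{equation}\label{smooth}
\|g(t)\|^2\le\frac{C_R}\tau\int_{t-\tau}^t\|g(s)\|^2ds,
\end{equation}
where $C_R$ is independent of $T$.
\end{lemma}

\begin{proof}
Here $G=\Gamma(f^1+f^2,g)$ and $\kappa=0$. Put $m=|f^1|_\nu+|f^2|_\nu$, $Pg=Z\cdot e$, and
$$
\Theta=\int_I\big\|m\,|g|_\nu\big\|^2dt,\qquad W=\|g(t_1)\|^2+\E_I^2+[Z]_I^2 .
$$
Lemmas \ref{L-energy} and \ref{L-korn}, together with (\ref{Gest}) and (\ref{Tg}), give
$$
W\le C\Big(\|g(t_0)\|^2+\Theta+\int_I\|g\|^2dt\Big).
$$
Since $\|m\|_\infty\le C\delta/\ve$, Ladyzhenskaya's inequality gives
$$
\big\|m\,|g|_\nu\big\|^2\le C\delta^2\ve^{-2}\big(\|g^\perp\|_\nu^2+\|Z-JZ\|^2\big)+C\|m\|_4^2\|Z\|\,\|JZ\|_{H^1}.
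$$
By (\ref{Jest}), $\Theta\le C\delta^2W+CW^{1/2}\big(\int_I\|m\|_4^4\|g\|^2dt\big)^{1/2}$. For small $\delta$ we conclude that
$$
W\le C\|g(t_0)\|^2+C\int_I\big(1+\|m\|_4^4\big)\|g\|^2dt .
$$
This holds for every right endpoint $t_1$, so Gronwall's lemma and Lemma \ref{L-ent} prove (\ref{stab}).

By Lemma \ref{L-apriori}, $\|f^i(s)\|\le C(1+R^2)$ for all $s\in I$. We obtain (\ref{smooth}) by applying (\ref{stab}) on $(s,t)$ and averaging in $s$.
\end{proof}

\subsection{Non-concentration}

The $L^4$ bound excludes concentration at most times. Comparing the solution with its own time translates excludes it at all times.

\begin{lemma}\label{L-conc}
If $\|f_0\|\le R$, then $b(t)\le C_R\big(\ve^2/\min\{t,1\}\big)^{1/12}$ for $t>0$.
\end{lemma}

\begin{proof}
Let $\tau=\frac12\min\{t,1\}$, and define $k$ by $\tau=k^3\ve^2$. We must show that $b(t)\le C_Rk^{-1/4}$. If $k\le1$, this follows from Lemma \ref{L-apriori}.

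Let $k>1$. H\"older's inequality gives $b^4\le C\ve^2\|m\|_4^4$. By Lemma \ref{L-ent}, there is $h\in(0,k\ve^2)$ with $b(t-h)^4\le C_R/k$. Note that $h<\tau$. Apply (\ref{smooth}) to the solutions $f$ and $f(\cdot-h)$, and then use (\ref{shift}) and Lemmas \ref{L-ent} and \ref{L-apriori}. We get
$$
\|f(t)-f(t-h)\|^2\le\frac{C_R}\tau\int_{t-\tau}^t\|f(s)-f(s-h)\|^2ds\le C_R\frac{h^2\ve^{-2}+\ve^2}\tau\le\frac{C_R}k .
$$
Since $b(t)\le b(t-h)+\|f(t)-f(t-h)\|$, the lemma follows.
\end{proof}

\paragraph{Proof of Theorem \ref{T-global} (completion).}
Let $N>2\tau_2$ and $N\ve^2\le1$. Suppose that the solution exists on $[0,t]$ with $t\ge N\ve^2$. Lemmas \ref{L-sup} and \ref{L-conc} give
$$
a(t)\le\frac\delta{4C_1}+C\ve+C_RN^{-1/12}.
$$
Fix $N=N(R)$ so large that, for small $\ve$, the right-hand side is at most $\delta/C_1$. Then Theorem \ref{T-local} extends the solution to $t+\tau_1\ve^2$. Thus a solution that reaches the time $N\ve^2$ is global. By repeated use of Theorem \ref{T-local}, it does reach that time if $C_1^{1+N/\tau_1}\delta_R\le\delta$. Since $\ve\le\delta_R$, all the conditions on $\ve$ hold if $\delta_R$ is small.

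The first bound in (\ref{diss}) follows from Lemma \ref{L-apriori}. For $t\ge1$ we have $b\le C_R\ve^{1/6}$ on $[t-\frac12,t]$. Iterating Lemma \ref{L-sup} on this interval gives $a(t)\le Ce^{-c/\ve^2}+C_R\ve^{1/6}$. \qed

\section{Singular limit}

To compare the attractors we need the limits both of solutions and of their normalized differences.

\begin{theorem}\label{T-limit}
Let $\ve_j\to0$ and $f_0^j\in\U_{\ve_j,R}$, with $f_0^j\rightharpoonup f_0$ in $L^2$. Let $0<\tau<T$.

\noindent$(i)$ $S_{\ve_j}(\cdot)f_0^j\to S_0(\cdot)\Pi f_0$ in $C([\tau,T];L^2)$.

\noindent$(ii)$ Let also $\tilde f_0^j\in\U_{\ve_j,R}$ and $\|\tilde f_0^j-f_0^j\|\le r_j$, where $0<r_j\to0$. Then there is $\xi_0\in\Hz$ with $\|\xi_0\|\le1$ such that, along a subsequence,
$$
r_j^{-1}\big(S_{\ve_j}(\cdot)\tilde f_0^j-S_{\ve_j}(\cdot)f_0^j\big)\to S_0'(\cdot,\Pi f_0)\xi_0\quad\mbox{in }L^2(0,T;L^2).
$$
\end{theorem}

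\begin{proof}
Let $f^j,\tilde f^j$ be the solutions. We treat the two cases together, putting
$$
g^j=f^j,\ \ \phi^j=f^j,\ \ \kappa=1,\qquad\mbox{or}\qquad g^j=(\tilde f^j-f^j)/r_j,\ \ \phi^j=\tilde f^j+f^j,\ \ \kappa=0 .
$$
In both cases $\T g^j+\ve_j^{-1}Lg^j=\Gamma(\phi^j,g^j)$.

\medskip
\noindent$(a)$ Compactness: By Lemmas \ref{L-apriori} and \ref{L-stab}, $\sup_t\|g^j\|$ and $\E_{(0,T)}$, taken with $\N=0$, are bounded. Lemma \ref{L-modes} shows that $\{g^j\}$ is precompact in $L^2(0,T;L^2)$. The microscopic parts are $O(\ve_j)$ in the $\nu$-norm. Hence, along a subsequence, $\int_0^T\|g^j-g\|_\nu^2dt\to0$. By Lemma \ref{L-wall},
$$
g\in L^\infty(0,T;\Hz)\cap L^2(0,T;\V_\kappa).
$$
We may assume that $g^j(0)\rightharpoonup g_0$. By (\ref{slow}), $(g^j,\xi)$ converges uniformly on $[0,T]$ for each $\xi\in\mathcal C$. Thus $g(0)=\Pi g_0$.

\medskip
\noindent$(b)$ The equation: For $\xi\in\mathcal C$, let $\hat\xi=L^{-1}(v\cdot\nabla\xi)$, which exists by (\ref{orth}). It is smooth and compactly supported in $x$, and $\nu\hat\xi\in L^2$. From (\ref{slow}),
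$$
\frac d{dt}(g^j,\xi)=\ve_j^{-1}(Lg^j,\hat\xi)=\big(\Gamma(\phi^j,g^j)-\T g^j,\hat\xi\big).
$$
By $(a)$ and (\ref{Gest}), we can pass to the limit in the sense of distributions. With $\phi=\lim\phi^j$ we obtain
\begin{equation}\label{weak}
\frac d{dt}(g,\xi)=\big(\Gamma(\phi,g)-v\cdot\nabla g,\hat\xi\big).
\end{equation}

\medskip
\noindent$(c)$ Identification: We use the classical computation of \cite{BGL}. Let $\mathsf A=(v\otimes v-\frac13|v|^2{\rm Id})\sm$ and $\mathsf B=\frac12v(|v|^2-5)\sm$. For $g=(\rho,u,\theta)\cdot e$ with $\dv u=0$, one has $\Gamma(g,g)=\frac12L(g^2/\sm)$, and
\begin{align*}
\int\big(\Gamma(g,g)-v\cdot\nabla g\big)L^{-1}\mathsf A\,dv&=u\otimes u-\tfrac13|u|^2{\rm Id}-k_1(\nabla u+\nabla u^T),\\
\int\big(\Gamma(g,g)-v\cdot\nabla g\big)L^{-1}\mathsf B\,dv&=\tfrac52\big(u\theta-k_2\nabla\theta\big).
\end{align*}
If $\xi\in\mathcal C$ has velocity $\varphi$ and temperature $\zeta$, then $v\cdot\nabla\xi=\mathsf A:\nabla\varphi+\mathsf B\cdot\nabla\zeta$. For $g\in\Hz$ we also have
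$$
(g,\xi)=\int_\Omega\Big(u\cdot\varphi+\tfrac52\big(\theta-\tfrac25\langle\theta\rangle\big)\zeta\Big)dx .
$$

In the first case $\phi=g$, so (\ref{weak}) is the weak form of (\ref{NSF}). By uniqueness, the whole sequence converges to $S_0(\cdot)\Pi f_0$. In the second case $\phi=2S_0(\cdot)\Pi f_0$, so (\ref{weak}) is the linearized system. This proves $(ii)$.

\medskip
\noindent$(d)$ Uniform convergence: By (\ref{smooth}), for $0<h<\tau/2$,
$$
\sup_{\tau\le t\le T}\|f^j(t)-f^j(t-h)\|^2\le C_{R,\tau}\int_h^T\|f^j(s)-f^j(s-h)\|^2ds .
$$
By $(a)$, the right-hand side tends to zero with $h$, uniformly in $j$. Thus $\{f^j\}$ is equicontinuous on $[\tau,T]$, and $(i)$ follows.
\end{proof}

\section{Attractors I}

Let $R_0=2C_2$ and $\B_\ve=\U_{\ve,R_0}$. This is a closed bounded subset of $L^2$. By (\ref{diss}), for each $R$ there are $T_R\ge1$ and $\ve(R)>0$ such that
\begin{equation}\label{absorb}
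S_\ve(t)\,\U_{\ve,R}\subset\B_\ve,\qquad t\ge T_R,\quad\ve\le\ve(R).
\end{equation}
The semidistance $d^H$ and the dimensions used below are defined in the Appendix.

\begin{theorem}\label{T-attr}
For all sufficiently small $\ve$ there is a nonempty compact set $\A_\ve\subset\B_\ve$ with the following properties.

\noindent$(i)$ $S_\ve(t)\A_\ve=\A_\ve$ for all $t\ge0$. If $\ve\le\ve(R)$, then
$$
\lim_{t\to\infty}d^H\big(S_\ve(t)\,\U_{\ve,R},\A_\ve\big)=0 .
$$

\noindent$(ii)$ The fractal dimension of $\A_\ve$ is bounded independently of $\ve$.

\noindent$(iii)$ There are $\xi_1,\dots,\xi_k\in\mathcal C$, independent of $\ve$ and $R$, which are determining. That is, let $g$ be the difference of two solutions starting in $\U_{\ve,R}$, with $\ve\le\ve(R)$. If $(g(t),\xi_i)\to0$ as $t\to\infty$ for every $i$, then $\|g(t)\|\to0$.
\end{theorem}

The proof rests on a quasi-stability inequality that is uniform in $\ve$. In this section $T=T_{R_0}$ and $I=(T-1,T)$.

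\begin{lemma}\label{L-qs}
There is an orthogonal projection $\Pi_*$ onto a finite-dimensional subspace of $\mathcal C$ such that, for all small $\ve$, the difference $g$ of any two solutions starting in $\B_\ve$ satisfies
$$
\|g(T)\|\le\tfrac14\|g(0)\|+C\|\Pi_*g\|_{L^2(I;L^2)},\qquad \|\Pi_*g\|_{H^1(I;L^2)}\le C\|g(0)\| .
$$
\end{lemma}

\begin{proof}
By Lemma \ref{L-stab}, $\|g(T)\|\le C\|g\|_{L^2(I;L^2)}$ and $\E_I\le C\|g(0)\|$. We take $\Pi_*=\Pi_\eta$ from Lemma \ref{L-modes}, with $C^2\eta\le1/4$.
\end{proof}

\paragraph{Proof of Theorem \ref{T-attr}.}
We use the covering argument of \cite{CL,MP}. Let $\Sigma\subset\B_\ve$ have diameter at most $r$. The projected trajectories $\Pi_*S_\ve(\cdot)f$, $f\in\Sigma$, lie in a ball of radius $Cr$ in $H^1(I;\R^k)$, where $k$ is the rank of $\Pi_*$. This ball is covered by $N_0$ sets of $L^2$-diameter at most $r/4C$, with $N_0$ independent of $r$ and $\ve$. By Lemma \ref{L-qs}, $S_\ve(T)\Sigma$ is a union of $N_0$ subsets of $\B_\ve$ of diameter at most $r/2$.

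It follows that the decreasing closed sets $\overline{S_\ve(jT)\B_\ve}$ are covered by $N_0^j$ sets of diameter at most $2^{1-j}R_0$. Hence their intersection $\A_\ve$ is nonempty and compact, they converge to it in the semidistance $d^H$, and $\dim_F\A_\ve\le\log_2N_0$. The attraction property follows from (\ref{absorb}).

The map $S_\ve(T)$ is continuous on $\B_\ve$ by (\ref{stab}), so $S_\ve(T)\A_\ve=\A_\ve$. For $t\ge0$, the set $S_\ve(t)\A_\ve=S_\ve(t+T)\A_\ve$ lies in $\B_\ve$ and is invariant under $S_\ve(T)$. It is therefore contained in $\A_\ve$. Conversely, if $jT\ge t$, then
$$
\A_\ve=S_\ve(t)S_\ve(jT-t)\A_\ve\subset S_\ve(t)\A_\ve .
$$
This proves $(i)$ and $(ii)$.

For $(iii)$, let $\xi_1,\dots,\xi_k$ be a basis of the range of $\Pi_*$. By (\ref{absorb}) and Lemma \ref{L-qs}, $\limsup_{t\to\infty}\|g(t)\|\le\frac14\limsup_{t\to\infty}\|g(t)\|<\infty$. \qed

\section{Upper-semicontinuity}

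\begin{theorem}\label{T-usc}
For all $R,\eta>0$ there are $T,\ve_1>0$ such that
$$
d^H\big(S_\ve(t)\,\U_{\ve,R},\A_0\big)\le\eta,\qquad t\ge T,\quad\ve\le\ve_1 .
$$
In particular, $\lim_{\ve\to0}d^H(\A_\ve,\A_0)=0$.
\end{theorem}

\begin{proof}
We argue by contradiction, in the manner of \cite{HR}. Choose $t_1>0$ such that $S_0(t_1)$ maps the ball of radius $R_0$ in $\Hz$ into the $\eta/2$-neighborhood of $\A_0$. We claim that $d^H(S_\ve(t_1)\B_\ve,\A_0)\le\eta$ for small $\ve$.

Otherwise, there are $\ve_j\to0$ and $f_0^j\in\B_{\ve_j}$ such that $S_{\ve_j}(t_1)f_0^j$ has distance greater than $\eta$ from $\A_0$. Along a subsequence, $f_0^j\rightharpoonup f_0$ with $\|\Pi f_0\|\le R_0$. Theorem \ref{T-limit} gives $S_{\ve_j}(t_1)f_0^j\to S_0(t_1)\Pi f_0$, contrary to the choice of $t_1$.

By (\ref{absorb}), the first assertion holds with $T=T_R+t_1$. The second follows from $\A_\ve\subset S_\ve(t_1)\B_\ve$.
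\end{proof}

\section{Attractors II}

We now replace the bound in Theorem \ref{T-attr}$(ii)$ by one that involves only the fluid equations.

\begin{theorem}\label{T-dim}
One has $\displaystyle\limsup_{\ve\to0}\dim_F\A_\ve\le\dim_L\A_0$.
\end{theorem}

For a single differentiable map, the fractal dimension is bounded by the Lyapunov dimension by \cite{Hunt,CI}. We adapt their idea of covering with radii that depend on the point. Differentiability is replaced by Theorem \ref{T-limit}$(ii)$.

\begin{proof}
Let $d>0$ be such that $\sup_{Y\in\A_0}\omega_d(S_0'(t,Y))<1$ for some $t>0$, and let $d'>d$. It is enough to show that $\dim_F\A_\ve\le d'$ for small $\ve$.

\medskip
\noindent$(i)$ Constants: Choose $C_3$ such that $\|S_0'(t,Y)\|\le C_3$ for $0\le t\le1$ and $Y\in\A_0$, and such that differences of solutions on $\A_\ve$ satisfy
\begin{equation}\label{C3}
\|g(T+1)\|\le C_3\|g\|_{L^2(T,T+1;L^2)},\qquad T\ge0 .
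\end{equation}
This is possible by (\ref{smooth}). Let $C_d$ be the constant of Theorem \ref{A-ell}. Take $\beta>0$ so small that $\beta'=C_d(4C_3^2)^d\beta$ satisfies
$$
\beta'<1,\qquad \beta'\sum_{i\ge1}2^{-i(d'-d)}\le1 .
$$
Since $\omega_d$ is submultiplicative, we can fix $T$ with $\omega_d(S_0'(T,Y))<\beta$ for all $Y\in\A_0$.

\medskip
\noindent$(ii)$ Covering linearized trajectories: Let $Y\in\A_0$. By Theorem \ref{A-ell}, the image of the unit ball under $S_0'(T,Y)$ is covered by $N$ sets of diameter at most $\lambda$, where $\lambda>0$ and $N\lambda^d\le C_d\beta$. Consequently, the set
$$
\mathcal K_Y=\big\{S_0'(\cdot,Y)\xi_0:\ \xi_0\in\Hz,\ \|\xi_0\|\le1\big\}\subset L^2(T,T+1;L^2)
$$
is covered by $N$ open sets of diameter at most $2C_3\lambda$. Define the integer $i=i(Y)$ by $2^{-i-1}<2C_3^2\lambda\le2^{-i}$. Then $1\le N\le\beta'2^{id}$, and so $i\ge1$.

\medskip
\noindent$(iii)$ Covering kinetic trajectories: We claim that there is an integer $j$ with the following property. For $\ve\le1/j$, each $f\in\A_\ve$ has an index $i\in\{1,\dots,j\}$ such that, for every $r\in(0,1/j]$, the set
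$$
S_\ve(T+1)\big(\A_\ve\cap\overline B(f,r)\big)
$$
is covered by at most $\beta'2^{id}$ sets of diameter at most $2^{-i}r$.

If not, for each large $j$ there are $\ve_j\le1/j$ and $f_j\in\A_{\ve_j}$ with no such index. By Theorem \ref{T-usc}, we may assume that $f_j\to Y\in\A_0$. For $j\ge i(Y)$, the index $i(Y)$ fails at some radius $r_j\le1/j$. Consider the functions
$$
r_j^{-1}\big(S_{\ve_j}(\cdot)\tilde f-S_{\ve_j}(\cdot)f_j\big),\qquad \tilde f\in\A_{\ve_j}\cap\overline B(f_j,r_j).
$$
For large $j$ they all belong to the union of the open sets of step $(ii)$. Indeed, by Theorem \ref{T-limit}$(ii)$, a sequence of exceptions would have a limit point in $\mathcal K_Y$.

If $\tilde f^1$ and $\tilde f^2$ give functions in the same open set, then (\ref{C3}) yields
$$
\|S_{\ve_j}(T+1)\tilde f^1-S_{\ve_j}(T+1)\tilde f^2\|\le2C_3^2\lambda r_j\le2^{-i(Y)}r_j .
$$
So the index $i(Y)$ does not fail at $r_j$. This contradiction proves the claim.

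\medskip
\noindent$(iv)$ Conclusion: Fix $\ve\le1/j$, and let $\mathsf N(r)$ be the least number of sets of diameter at most $r$ that cover $\A_\ve$. Let $r\le2^{-j}/j$. The points of index $i$ are covered by $\mathsf N(2^ir)$ closed balls of radius $2^ir$ centered at such points. By invariance and $(iii)$,
$$
\mathsf N(r)\le\beta'\sum_{i=1}^j2^{id}\,\mathsf N(2^ir).
$$
By the choice of $\beta'$, this implies
$$
r^{d'}\mathsf N(r)\le\max_{1\le i\le j}(2^ir)^{d'}\mathsf N(2^ir).
$$
The function $r^{d'}\mathsf N(r)$ is bounded on $[2^{-j}/j,1/j]$, and hence, by induction, on $(0,1/j]$. Therefore $\dim_F\A_\ve\le d'$.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

We gather here the definitions and the classical tools used above.

\medskip
\noindent{\bf Definitions.}
\medskip

For $A,B\subset L^2$ we put $d^H(A,B)=\sup_{f\in A}\inf_{g\in B}\|f-g\|$. The fractal dimension of a compact set is
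$$
\dim_FA=\limsup_{r\to0}\frac{\log\mathsf N(r)}{\log(1/r)},
$$
where $\mathsf N(r)$ is the least number of sets of diameter at most $r$ that cover $A$.

Let $\Lambda$ be a compact operator on a Hilbert space, with singular values $\alpha_1\ge\alpha_2\ge\cdots$. For $d=k+s$, where $k\ge0$ is an integer and $0<s\le1$, put $\omega_d(\Lambda)=\alpha_1\cdots\alpha_k\alpha_{k+1}^s$. This quantity is submultiplicative \cite[Chapter V]{Temam}. The Lyapunov dimension of $\A_0$ is
$$
\dim_L\A_0=\inf\Big\{d>0:\ \sup_{Y\in\A_0}\omega_d(S_0'(t,Y))<1\mbox{ for some }t>0\Big\}.
$$

\medskip
\noindent{\bf The fluid attractor.}
\medskip

The pair $(u_1,u_2)$ in (\ref{NSF}) solves the planar Navier--Stokes equations with tangential boundary data. Their weak solutions are unique, and there is an absorbing ball in $H^1$ \cite{Temam,MW}. The components $u_3$ and $\theta$ then solve linear advection-diffusion equations. The nonlocal term only replaces the $L^2$ product by the equivalent product $\int_\Omega(\theta-\frac25\langle\theta\rangle)\zeta\,dx$. After subtracting an extension of the boundary data, the usual $L^2$ and $H^1$ estimates therefore apply.

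Thus (\ref{NSF}) has a unique weak solution in $L^\infty(0,T;\Hz)\cap L^2(0,T;\V_1)$ for each initial value in $\Hz$, and $S_0(t)$ has a global attractor $\A_0$. The same estimates give uniqueness for the linearized system in $L^\infty(0,T;\Hz)\cap L^2(0,T;\V_0)$. They also show that $S_0'(1,Y):\Hz\to H^1$ is bounded uniformly in $Y\in\A_0$. Its singular values then tend to zero uniformly, so $\dim_L\A_0<\infty$.

\medskip
\noindent{\bf A Korn inequality.}
\medskip

The next statement follows from the representation formulas of Smith \cite{Smith}. We include the short proof.

\begin{theorem}\label{A-korn}
Let $\mathcal O=(0,\Lambda)\times\Omega$ with $\Lambda\ge1$, and let $\mathbb A$ be given by $(\ref{Aop})$. Suppose that $p,G_0,G_1\in L^2(\mathcal O)$ and $\mathbb Ap=G_0+\dv G_1$ in $\mathcal O$. Then $p=p^1+p^2$, where
$$
\|p^1\|_{H^1}\le C\big(\|p\|_{L^2}+\|G_0\|_{L^2}\big),\qquad \|p^2\|_{L^2}\le C\|G_1\|_{L^2},
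$$
and $C$ is independent of $\Lambda$.
\end{theorem}

\begin{proof}
By the cone property, there is a finite partition of unity on $\overline{\mathcal O}$, with cardinality and $C^1$ norms independent of $\Lambda$, with the following property. To each member $\chi$ corresponds a closed cube $\mathsf Q\subset\R^3$, also independent of $\Lambda$, such that $y-r\mathsf Q\subset\mathcal O$ for $y\in\mathcal O\cap\operatorname{supp}\chi$ and $0<r\le1$.

Choose $\eta\in C_c^\infty(\operatorname{int}\mathsf Q)$ with integral one and vanishing first moments, and write $\eta_r=r^{-3}\eta(\cdot/r)$. Each $y_i\eta$ has integral zero, so it is the divergence of a smooth field supported in $\mathsf Q$. Hence, for some smooth $\eta^{ij}$ supported in $\mathsf Q$,
$$
-\partial_r\eta_r=r^{-1}(\dv(y\eta))_r=r\sum_{i,j}\partial_i\partial_j(\eta^{ij}_r).
$$
Every second derivative of $p$ is a linear combination of first derivatives of $\mathbb Ap$. Therefore $-\partial_r\eta_r*p=\phi_r*\mathbb Ap$, with a smooth matrix $\phi$ supported in $\mathsf Q$. On $\mathcal O\cap\operatorname{supp}\chi$ we obtain
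$$
p=\Big(\eta*p+\int_0^1\phi_r*G_0\,dr\Big)+\int_0^1\phi_r*\dv G_1\,dr,
$$
where $p,G_0,G_1$ are extended by zero. The Fourier multiplier $\int_0^1\hat\phi(r\xi)\,dr$ is bounded by $C(1+|\xi|)^{-1}$. So the two terms satisfy the required bounds. We multiply by $\chi$ and sum.
\end{proof}

\medskip
\noindent{\bf Uniqueness for the wave equation.}
\medskip

The following is a consequence of the boundary observability inequality \cite{Lions}.

\begin{theorem}\label{A-wave}
Let $q$ be a finite energy solution of $\partial_s^2q=c^2\Delta q$ in $\Omega$, on a time interval longer than $2\operatorname{diam}\Omega/c$. If $q=\partial_nq=0$ on $\partial\Omega$, then $q=0$.
\end{theorem}

\medskip
\noindent{\bf Covering of ellipsoids.}

\begin{theorem}[{cf. \cite[Chapter V]{Temam}}]\label{A-ell}
If $\omega_d(\Lambda)<\beta$, then the image of the unit ball under $\Lambda$ is covered by $N$ sets of diameter at most $\lambda$, where $\lambda>0$ and $N\lambda^d\le C_d\beta$. The constant $C_d$ depends only on $d$.
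\end{theorem}

\begin{proof}
Increase the $\alpha_i$ slightly, so that they are positive and still $\omega_d<\beta$. Cover the box $\prod_{i\le k}[-\alpha_i,\alpha_i]$ by at most $\prod_{i\le k}(2\alpha_i/\alpha_{k+1})$ cubes of side $2\alpha_{k+1}$. In the remaining directions the image lies in a ball of radius $\alpha_{k+1}$. We take $\lambda=2\sqrt{k+1}\,\alpha_{k+1}$.
\end{proof}

\end{document}
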